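\documentclass[12pt,reqno]{amsart}
\usepackage{times}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Norm inflation, sparseness, and the scaling gap]{Norm inflation, sparseness, and the scaling gap for the Navier--Stokes equations}
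\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unforced three-dimensional Navier--Stokes equations propagate no bound whose scaling lies strictly between the energy and the critical level, within a class of norms containing the Lebesgue, Lorentz, Morrey, Sobolev, and Besov norms. In particular, the kinetic energy is the only supercritical norm of the energy density which is propagated. For generic data in $L^2\cap L^p$, $2<p<3$, every Leray--Hopf solution is unbounded in $L^p$ near the initial time. We also prove that the \emph{a priori} sparseness exponents of Gruji\'c and Xu are the best supercritical ones which the equations propagate, at every order of differentiation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the `scaling gap' for the Navier--Stokes equations
\begin{equation}\label{eq:ns}
\p_t u+u\cdot\nabla u-\Delta u+\nabla q=0,\qquad \nabla\cdot u=0\qquad\text{in }\R^3\times(0,\infty).
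\end{equation}
The energy inequality controls solutions in $L^2$, whereas regularity requires control at the level of $L^3$. One would like an \emph{a priori} estimate somewhere in between, and the sparseness program of Gruji\'c and coauthors~\cite{Gru,BFG,GX} is an attempt to find one. Albritton and Bradshaw~\cite{AB} observed that the \emph{a priori} sparseness classes of that program have the homogeneity of $L^2$. They also showed that, on a family of model blow-up scenarios, these classes exclude exactly what finite energy excludes. The underlying question remained: do the equations propagate \emph{any} bound inside the gap?

We give a negative answer in two settings. The first is a wide class of norms, in which we show that the energy is alone. The second is the family of sparseness classes itself. All of our counterexamples are exact solutions of~\eqref{eq:ns}, without forcing.

\subsection{Introduction to norms in the scaling gap}

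We begin with the norms which measure the size of a function.

\begin{definition}[Function norm]
A \emph{function norm} $\|\cdot\|_Z$ is a map from the non-negative measurable functions on $\R^3$, modulo null sets, to $[0,\infty]$ which is positively homogeneous, subadditive, monotone, and translation invariant, and which satisfies
\[
0<\|\one_{B_1}\|_Z<\infty,\qquad \|\liminf_n f_n\|_Z\le\liminf_n\|f_n\|_Z,
\]
and $\|f(\lambda\,\cdot)\|_Z\le C\|f\|_Z$ for $\frac12\le\lambda\le2$. It is \emph{$2$-convex} if $f\mapsto\|f^{1/2}\|_Z^2$ is also subadditive.
\end{definition}

For a vector field we write $\|u\|_Z=\||u|\|_Z$. Thus $2$-convexity means that $\|u\|_Z^2$ is a norm of the energy density $|u|^2$.

To accommodate derivatives, let $P_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley projections, with radial symbols. Given an exponent $p$, we set
\[
[u]_N=N^{-\frac3p}\|(P_Nu)(\cdot/N)\|_Z,\qquad
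\|u\|_{\cB_1}=\sum_N[u]_N,\qquad \|u\|_{\cB_\infty}=\sup_N\,[u]_N .
\]
Both norms scale like $L^p$ under dyadic dilations, so they lie in the gap exactly when
\begin{equation}\label{eq:kappa}
2<p<3,\qquad\text{that is,}\qquad \kappa:=\frac3p-1\in\Big(0,\frac12\Big).
\end{equation}
For $Z=L^r$ they are the norms of $\dot B^s_{r,1}$ and $\dot B^s_{r,\infty}$ with $s=3/r-3/p$. If $Z$ itself scales like $L^p$, then $[u]_N=\|P_Nu\|_Z$ and
\begin{equation}\label{eq:sandwich}
C^{-1}\|u\|_{\cB_\infty}\le\|u\|_Z\le\|u\|_{\cB_1},\qquad u\in L^2 .
\end{equation}

Our approach is to test the norm on a vortex ring. Let $\cC_\rho$ be the horizontal circle of radius $\rho$ about the origin and $T_\rho$ its neighborhood of radius one. Define
\[
\Psi(\rho)=\|\one_{T_\rho}\|_Z,\qquad \Phi(\rho)=\rho^{-\kappa}\Psi(\rho),\qquad
\theta(Z)=\limsup_{\rho\to\infty}\frac{\log\Psi(\rho)}{\log\rho}.
\]
A thin ring of radius $R$ and unit circulation has speed about $N$ at distance $1/N$ from its core. Heuristically, then, $[u]_N\approx R^\kappa\Phi(NR)$, and there are two possibilities.

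If $\theta(Z)>\kappa$, thin rings are \emph{heavy}: they have a large norm but only logarithmically large energy. A background flow of negligible norm can then stretch such a ring by a factor $\lambda$, and the norm grows by about $\lambda^\kappa$.

If $\theta(Z)\le\kappa$, thin rings are \emph{light}. When $Z$ is $2$-convex, the same is then true of any axisymmetric distribution of energy far from the axis. In the head-on collision of two rings, all of the energy leaves the axis, so the norm becomes arbitrarily small. Reversing time in the Euler equations gives growth.

Since the norms are supercritical, viscosity can be scaled away in both cases. We obtain the following.

\begin{theorem}[Norm inflation]\label{thm:inflation}
Let $2<p<3$, and let $Z$ be a function norm which is $2$-convex or satisfies $\theta(Z)>\kappa$. For every $M\ge1$ there are a global smooth solution of~\eqref{eq:ns}, with $u_0\in H^\infty$, and a time $t<1/M$ such that
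\[
\|u_0\|_{L^2}+\|u_0\|_{\cB_1}<\frac1M,\qquad \|u(t)\|_{\cB_\infty}>M .
\]
\end{theorem}

The inflation holds simultaneously in every norm between $\cB_1$ and $\cB_\infty$. Section~\ref{sec:examples} lists the classical spaces which this covers. For norms of the energy density, we have a complete classification.

\begin{corollary}[Characterization of the energy]\label{cor:energy}
Let $Z$ be a $2$-convex function norm which is supercritical, in the sense that $\|f(\lambda\,\cdot)\|_Z=\lambda^{-3/p}\|f\|_Z$ for all $\lambda>0$ and some $0<p<3$. The following are equivalent:
\begin{enumerate}
\item \emph{(A priori bound).} There is $\delta>0$ such that every global $H^\infty$ solution of~\eqref{eq:ns} with $\|u_0\|_{L^2}+\|u_0\|_Z\le\delta$ satisfies $\|u(t)\|_Z\le1/\delta$ for $t\le\delta$.
\item \emph{(Energy).} The norm $Z$ is equivalent to the norm of $L^2$.
\end{enumerate}
\end{corollary}

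The loss is also typical and instantaneous. We take Leray--Hopf solutions to be weakly continuous in $L^2$.

\begin{theorem}[Generic loss]\label{thm:generic}
Let $p$ and $Z$ be as in Theorem~\ref{thm:inflation}. Let $X$ be a Banach space with continuous embeddings $L^2_\sigma\cap\cB_1\subset X\subset L^2_\sigma$, in which $X\cap H^\infty$ is dense. For a residual set of $u_0\in X$, every Leray--Hopf solution with initial data $u_0$ satisfies
\[
\limsup_{t\to0^+}\|u(t)\|_{\cB_\infty}=\infty .
\]
\end{theorem}

For example, with $Z=L^p$ and $X=L^2_\sigma\cap L^p$, generic data have no Leray--Hopf solution which is bounded in $L^p$ near $t=0$.

\subsection{Consequences for `asymptotic criticality'}

Let $k\ge0$, and let $\|\nabla^ku\|_\infty$ denote the largest $L^\infty$ norm of a derivative $\p^\zeta u_i$ with $|\zeta|=k$. Fix $\varepsilon,\beta\in(0,1)$ with $\varepsilon(1+\beta)>1$. Following~\cite{BFG,GX}, we call $\nabla^ku$ \emph{sparse at scale $\ell$} if each of the sets
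\[
\{\pm\p^\zeta u_i>\beta\|\nabla^ku\|_\infty\},\qquad|\zeta|=k,
\]
occupies at most the fraction $\varepsilon$ of every ball of radius $\ell$. The class $Z^{(k)}_\alpha$ asks for sparseness at a scale comparable to $\|\nabla^ku\|_\infty^{-\alpha}$. The energy inequality provides this for $\alpha=1/(k+\frac32)$, while the critical exponent is $1/(k+1)$. No exponent in between is propagated.

\begin{theorem}[Loss of sparseness]\label{thm:sparse}
Let $k\ge0$ and $\alpha=1/(k+\frac3p)$ with $2<p<3$. For every $M\ge1$ there are a global smooth solution of~\eqref{eq:ns} with $\|u_0\|_{L^2}<1/M$ and a time $t<1/M$ such that
\begin{enumerate}
\item $\nabla^ku_0$ is sparse at every scale $\ell\ge M^{-1}\|\nabla^ku_0\|_\infty^{-\alpha}$;
\item $\nabla^ku(t)$ is sparse at no scale $\ell\le M\|\nabla^ku(t)\|_\infty^{-\alpha}$;
\item $\|u_0\|_{\cM^p_2}<1/M$ and $\|u(t)\|_{\dot B^{-3/p}_{\infty,\infty}}>M$.
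\end{enumerate}
\end{theorem}

Here $\|f\|_{\cM^p_q}=\sup_{x,\rho}\rho^{3/p-3/q}\|f\|_{L^q(B_\rho(x))}$ is the Morrey norm.

The scope of these results is as follows. They disprove estimates of a quantity in terms of its own initial value and the energy, even for small data and short times. They do not exclude estimates which also use a stronger norm of the data, and they produce no singularity from smooth data.

\subsection{Existing literature}

The absence of a controlled quantity better than the energy is often named as the main obstacle in the regularity problem, see~\cite{Tao}. Weak solutions with $L^p$ data, $2<p<3$, were constructed by Calder\'on~\cite{Cal}, and norm inflation in the critical space $\dot B^{-1}_{\infty,\infty}$ is due to Bourgain and Pavlovi\'c~\cite{BP}.

The closest earlier results are those of Luo, who proved norm inflation in $H^s$ for $0<s<1/2$~\cite{Luo1} and in supercritical Besov spaces with $s\ne0$~\cite{Luo2}. Those cases of Theorem~\ref{thm:inflation} are therefore his. His mechanism is the mixing and unmixing of a nearly passive component of the velocity, which to leading order preserves its distribution function. To our knowledge, the Lebesgue, Lorentz, and Morrey cases, the classification in Corollary~\ref{cor:energy}, and Theorem~\ref{thm:sparse} are new.

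Blow-up with a smooth force was recently obtained in~\cite{OAI}, see also~\cite{LR}. A discretely self-similar singularity without forcing has been announced by Alp\"oge and Buckmaster, as reported in~\cite{NGS}. We use neither result. Note that a singularity of size $(|x|+\sqrt{-t})^{-1}$ is locally bounded in $L^p$ for all $p<3$, so it does not decide our question.

We borrow four ideas.
\begin{itemize}
\item The use of the logarithmic energy to show that a thin ring remains concentrated is due to Benedetto, Caglioti, and Marchioro~\cite{BCM}.
\item Producing a large strain by superposing many scales follows~\cite{BL,KS,Elg}.
\item The monotone quantity for anti-parallel flows comes from Choi and Jeong~\cite{CJ}. See also~\cite{GMT,EY}; in particular, identity~\eqref{eq:morawetz} and its use to show that vorticity escapes should be compared with~\cite{EY}.
\item Deducing sparseness from a weak norm by duality is the argument of~\cite{FGL}.
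\end{itemize}

\section{Preliminaries}

Unless stated otherwise, we assume~\eqref{eq:kappa}, and constants $C,c$ may depend on $Z$ and $p$. We write $x=(r\cos\vartheta,r\sin\vartheta,z)$, $y=(r,z)$, and $A=\diag(1,1,-2)$.

By an \emph{axisymmetric flow} we mean a divergence-free field $u=u_re_r+u_ze_z\in H^\infty$, with $u_r$ and $u_z$ independent of $\vartheta$, whose vorticity $\vec\omega=\omega e_\vartheta$ is compactly supported away from the axis. For such data, the Euler and Navier--Stokes equations have unique global $H^\infty$ solutions~\cite{Lad,UY,MB}. The Euler solution remains an axisymmetric flow and transports $\xi=\omega/r$. Equivalently, it transports the measure $\omega\,dr\,dz$.

We use two standard facts. The first, see~\cite{AHK}, is
\begin{equation}\label{eq:ur}
|u_r|/r\le C|x|^{-2}*|\xi|,\qquad\text{hence}\qquad \|u_r/r\|_{L^\infty}\le C\|\xi\|_{L^2}^{2/3}\|\xi\|_{L^\infty}^{1/3}.
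\end{equation}
The second, see~\cite{FS}, is the formula for the energy. With $dm=\omega\,dr\,dz$ and $\sigma=|y-y'|/\sqrt{rr'}$,
\begin{equation}\label{eq:F}
\|u\|_{L^2}^2=\iint\sqrt{rr'}\,F(\sigma)\,dm\,dm,\qquad \Big|F(\sigma)-\log_+\frac1\sigma\Big|\le C,
\end{equation}
where $F(\sigma)=\int_0^\pi(\sigma^2+2-2\cos\vartheta)^{-1/2}\cos\vartheta\,d\vartheta$.

\subsection{Upper bounds for the norm}

Let $\chi=\la x\ra^{-4}$. The Fatou property gives Minkowski's integral inequality, so $\|\chi*f\|_Z\le C\|f\|_Z$. Since $\chi\le C\chi*\one_{B_1}$ and $\la\dist(\cdot,\cC_\rho)\ra^{-4}\le C\chi*\one_{T_\rho}$, we have
\begin{equation}\label{eq:tails}
\|\chi\|_Z<\infty,\qquad \|\la\dist(\cdot,\cC_\rho)\ra^{-4}\|_Z\le C\Psi(\rho).
\end{equation}
If $\rho,\rho'\ge1$ differ by at most a factor of two, then $T_{\rho'}$ is covered by a bounded number of translates of $(\rho'/\rho)T_\rho$. By iteration,
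\begin{equation}\label{eq:doubling}
\Phi(\rho')\le C\max(\rho'/\rho,\rho/\rho')^{C}\,\Phi(\rho),\qquad\rho,\rho'\ge1 .
\end{equation}

Fix a smooth $\varphi\ge0$, supported in the unit disc, with $\int\varphi=1$. For $0<a<1/2$, the \emph{thin ring} $w^a$ is the axisymmetric flow with $\omega=a^{-2}\varphi((r-1)/a,z/a)$.

\begin{lemma}\label{lem:upper}
Every axisymmetric flow $u$ has $\|u\|_{\cB_1}<\infty$. For every $j$,
\begin{equation}\label{eq:ringnorm}
\sum_{N<1}[w^a]_N\le C,\qquad [w^a]_N\le C_j\la Na\ra^{-j}\Phi(N)\quad\text{for }N\ge1 .
\end{equation}
If $Z$ is $2$-convex, then every axisymmetric flow satisfies
\begin{equation}\label{eq:convex}
[u]_N^2\le CN^{1-2\kappa}\int|P_Nu|^2\,\frac{\Psi(\la Nr\ra)^2}{\la Nr\ra}\,dx .
\end{equation}
\end{lemma}

\begin{proof}
We have $P_Nu=N^2K(N\cdot)*\vec\omega$ for a Schwartz kernel $K$ whose moments all vanish. For $N\le1$, this gives $|P_Nu|\le CN^2\chi(Nx)$, with $C$ depending only on $\|\vec\omega\|_{L^1}$ and the size of the support. For $N\ge1$, it gives $|P_Nu|\le C_jN^{-j}\chi(Nx)$. Since $3/p<2$, the first claim and the first part of~\eqref{eq:ringnorm} follow.

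The vorticity of $w^a$ has mass at most $C/N$ in any ball of radius $1/N$, and each derivative costs a factor $1/a$. Therefore
\[
|P_Nw^a|\le C_jN\la Na\ra^{-j}\la N\dist(x,\cC_1)\ra^{-4},\qquad N\ge1,
\]
and~\eqref{eq:tails} completes the proof of~\eqref{eq:ringnorm}.

For~\eqref{eq:convex}, put $\|f\|_Y=\|f^{1/2}\|_Z^2$ and $g=|P_Nu|^2(\cdot/N)$. The reproducing formula for band-limited functions and the Cauchy--Schwarz inequality give $g\le C\chi*g$. Let $\pi_x$ be the uniform probability measure on the circle through $x$ about the axis. Since $g$ is axisymmetric, $g=\int g(x)\pi_x\,dx$. Now $\one_{B_1}*\pi_x\le C\la r\ra^{-1}\one_{T_r+ze_z}$, and hence
\[
\|\chi*\pi_x\|_Y\le C\la r\ra^{-1}\Psi(\la r\ra)^2 .
\]
Minkowski's inequality in $Y$ and a change of variables give~\eqref{eq:convex}, because $3-6/p=1-2\kappa$.
\end{proof}

\subsection{Axisymmetric Euler flows}

We will twice use that $\int_0^\pi f(\vartheta)\cos\vartheta\,d\vartheta\ge0$ when $f$ is non-increasing.

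\begin{lemma}\label{lem:identities}
Let $w$ be an axisymmetric flow and $dm=\omega\,dr\,dz$. Then
\begin{equation}\label{eq:moments}
\int w\cdot\nabla(r^2)\,dm=0,\qquad \Big|\int w\cdot\nabla(\la x\ra r^2)\,dm\Big|\le C\|w\|_{L^2}^2 .
\end{equation}
If $\omega\ge0$, then
\begin{equation}\label{eq:work}
-2\int w\cdot Aw\,dx\ge\|w\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $g=1$ or $g=\la x\ra$, and let $\Theta=\curl(gre_\vartheta)$. A direct computation gives $(w\times\vec\omega)\cdot\Theta=\xi\,w\cdot\nabla(gr^2)$. Since $w=O(|x|^{-3})$, we may integrate by parts:
\[
2\pi\int w\cdot\nabla(gr^2)\,dm=\int(w\times\vec\omega)\cdot\Theta\,dx=\int w\otimes w:\nabla\Theta\,dx .
\]
Here $\nabla\Theta$ vanishes in the first case and is bounded in the second.

Inequality~\eqref{eq:work} is equivalent to $\int(w_z^2-w_r^2)\ge0$. The Fourier transform of $\vec\omega$ is horizontal and orthogonal to the frequency $\mathsf k$. Hence this integral is the quadratic form of $\vec\omega$ with multiplier $|\mathsf k|^{-2}-2\mathsf k_3^2|\mathsf k|^{-4}$. Passing to its kernel,
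\[
\int(w_z^2-w_r^2)\,dx=\frac1{4\pi}\iint\frac{(z-z')^2}{|x-x'|^3}\,\omega\,\omega'\cos(\vartheta-\vartheta')\,dx\,dx' .
\]
The fraction decreases as the angle between $x$ and $x'$ increases, so the integral is non-negative.
\end{proof}

An axisymmetric flow is \emph{anti-parallel} if $\omega$ is odd in $z$ and $z\omega\le0$. The Euler equations preserve this property. Such flows supply both of our mechanisms.

\begin{lemma}[Large strain]\label{lem:strain}
For every $\lambda\ge2$ there are an anti-parallel Euler solution $\bar v$ and $T>0$ such that
\[
\bar v(0,t)=0,\qquad\nabla\bar v(0,t)=s(t)A,\qquad s\ge0,\qquad\int_0^Ts\,dt=\log\lambda .
\]
\end{lemma}

\begin{proof}
For any anti-parallel flow, symmetry and the Biot--Savart law give $\bar v(0)=0$ and $\nabla\bar v(0)=sA$, where $s=s_0$ and
\[
s_\rho=\frac34\iint_{|y|>\rho}\frac{r^2|z|}{|y|^5}\,|\omega|\,dr\,dz\in[0,s].
\]
Split the Biot--Savart integral at radius $2|x|$ and expand the outer part to first order. This gives
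\begin{equation}\label{eq:key}
|\bar v(x)-s_{2|x|}Ax|\le C|x|\,\|\omega\|_{L^\infty}.
\end{equation}

Take a non-zero smooth $0\le\psi\le1$ supported in $\{1<|y|<2,\ \min(r,z)>|y|/2\}$, and let
\[
\omega_0=-\operatorname{sgn}(z)\sum_{j=1}^n\psi(2^{-j}r,2^{-j}|z|).
\]
Put $\tau=c\lambda^{-4}$ with $c$ small, and suppose that $\int_0^\tau s\,dt<\log\lambda$. Consider the trajectories $x(t)$ which start in the support of $\omega_0$. Along them,
\[
|\omega|=|\omega_0|\,\frac{r(t)}{r(0)}\le2\,\frac{|x(t)|}{|x(0)|},\qquad \frac d{dt}\log|x|\le s+C\|\omega\|_{L^\infty},
\]
the latter by~\eqref{eq:key}. A continuity argument gives $|x(t)|\le2\lambda|x(0)|$ and $\|\omega\|_{L^\infty}\le4\lambda$ on $[0,\tau]$. Using~\eqref{eq:key} again,
\[
\frac{dr}{dt}\ge-C\lambda^2|x(0)|,\qquad\frac{d|z|}{dt}\ge-2s|z|-C\lambda^2|x(0)| .
\]
Thus $r\ge|x(0)|/4$ and $|z|\ge\lambda^{-2}|x(0)|/4$ on $[0,\tau]$. Since $\omega\,dr\,dz$ is transported,
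\[
s(t)\ge c_\lambda\iint|y|^{-2}|\omega_0|\,dr\,dz=c_\lambda'\,n\qquad\text{on }[0,\tau].
\]
This is a contradiction when $n$ is large, and the lemma follows.
\end{proof}

\begin{lemma}[Escape of the energy]\label{lem:escape}
For every anti-parallel Euler solution $u$, there are times $t_n\to\infty$ such that
\[
\int_{r\le\rho}|u(x,t_n)|^2\,dx\to0\qquad\text{for every }\rho>0 .
\]
\end{lemma}

\begin{proof}
Let $H(t)=\iint_{z>0}z|\omega|\,dr\,dz$. Recall that $\omega=\p_zu_r-\p_ru_z\le0$ in $\{z>0\}$, that $u_z=0$ on $\{z=0\}$, and that $u_r=0$ on the axis. Integration by parts and incompressibility give
\begin{equation}\label{eq:morawetz}
H'=-\iint_{z>0}u_z\,\omega\,dr\,dz=-\iint_{z>0}\frac{u_r^2}{r}\,dr\,dz-\frac12\int_0^\infty u_z(0,z)^2\,dz .
\end{equation}
Since $H\ge0$, there are $t_n\to\infty$ with $\|u_r(t_n)/r\|_{L^2}\to0$.

Any weak $L^2$ limit of $u(t_n)$ is vertical and divergence free. It is therefore independent of $z$, and so it vanishes. Thus $\omega(t_n)\to0$ in distributions. As $\xi$ is bounded and has one sign in each half-space, $\xi(t_n)\to0$ in $L^1_{\rm loc}$. Moreover, $\int_{|z|>h}|\xi|\,dx\le4\pi H(0)/h$. Hence, for every $R$,
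\[
\xi(t_n)\one_{r\le R}\to0\qquad\text{in }L^1\text{ and in }L^{6/5}.
\]

Write $u=u^1+u^2$, where $u^1$ is generated by the vorticity in $\{r\le R\}$. Then $\|u^1(t_n)\|_{L^2}\le CR\|\xi(t_n)\one_{r\le R}\|_{L^{6/5}}\to0$. The field $u^2$ is harmonic in $\{r<R\}$. For $\rho\le R/4$, the mean value inequality on balls of radius $R/2$ gives
\[
\int_{r\le\rho}|u^2|^2\,dx\le C(\rho/R)^2\|u^2\|_{L^2}^2 .
\]
Since the energy is conserved, it remains to send $n\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Main results}

We first prove unbounded growth for the Euler equations, in the heavy and light cases separately. We then restore the viscosity.

\subsection{Heavy rings}

The next proposition says that a thin ring survives being stretched. It is important that the constants $K$ and $c$ do not depend on $\lambda$.

\begin{proposition}\label{prop:stretch}
There are absolute constants $K,\lambda_0\ge3$ and $c>0$ with the following property. Fix $\lambda\ge\lambda_0$ and $\delta>0$, put $L=\log\lambda$, and take $\bar v$ and $T$ from Lemma~\ref{lem:strain}. Let $a$ be sufficiently small, let $a^{-\delta}/2<D\le a^{-\delta}$, and put $v(x,t)=D\bar v(x/D,t)$.

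Let $u$ be the Euler solution with initial data $v(0)+w^a$. Write $\xi=\xi_1+\xi_2$, where $\xi_1\ge0$ and $\xi_2$ are transported by $u$ from the ring and from $v(0)$, respectively. Then there is a point $y_*=(r_*,z_*)$ such that
\begin{equation}\label{eq:concentration}
\lambda L^{-2}\le r_*\le\lambda L^2,\qquad\iint_{|y-y_*|\le2Kar_*}r\,\xi_1(y,T)\,dr\,dz\ge\frac cL .
\end{equation}
\end{proposition}

\begin{proof}
Constants denoted by $C$ or $c$ are absolute, while those in $\les$ and $O(\cdot)$ may depend on $\lambda$ and $\delta$. All estimates are uniform on $[0,T]$. Put $\Lambda=\log(1/a)$. Any power of $\Lambda$ times a negative power of $D$ tends to zero as $a\to0$.

The field $v$ solves the Euler equations and satisfies
\begin{equation}\label{eq:v}
|v|\les|x|,\qquad|\nabla v-sA|+|v_r/r-s|\les\min(1,|x|/D).
\end{equation}
Its relative vorticity $\xi_v$ satisfies $|\xi_v|\les D^{-1}$ and $|\nabla\xi_v|\les D^{-2}$. It is supported in a fixed shell $\mathcal S$ on which $|x|$ is comparable to $D$.

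Let $\eta=\xi_2-\xi_v$, and let $w$ and $b$ be the velocities generated by $\xi_1$ and $\eta$. Then $W:=u-v=w+b$. The measure $dm=r\xi_1\,dr\,dz$ has mass one and density at most $Ca^{-2}r$.

On the set $\{\sigma\le1\}$ we have $r/3\le r'\le3r$ and $|y-y'|\le2\sigma r$. For $0<\ell\le\tau\le1$, we have $\log_+\frac\tau\sigma\le\one_{\sigma\le\tau}\log\frac\tau\ell+\log_+\frac\ell\sigma$. The density bound therefore gives
\begin{equation}\label{eq:log}
\int\sqrt{rr'}\log_+\frac\tau\sigma\,dm(y')\le Cr\Big(m\{y':\sigma\le\tau\}\log\frac\tau\ell+a^{-2}r^3\ell^2\Big).
\end{equation}
Take $\tau=1$ and $\ell=a\la r\ra^{-3/2}$, and use~\eqref{eq:F}. We find that the velocity generated by any restriction $m'$ of $m$ has squared $L^2$ norm at most
\begin{equation}\label{eq:part}
C\int(\Lambda r+r^2)\,dm' .
\end{equation}
In particular, $\|w^a\|_{L^2}^2\le C\Lambda$. Initially $\sigma\le Ca$ on the support of $m\otimes m$, so~\eqref{eq:F} also gives
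\begin{equation}\label{eq:E0}
\|w^a\|_{L^2}^2\ge\Lambda-C .
\end{equation}

1. \emph{The background.} Since $u$ and $v$ are Euler solutions,
\begin{equation}\label{eq:W}
\frac d{dt}\|W\|_{L^2}^2=-2\int(W\cdot\nabla v)\cdot W\,dx,
\end{equation}
and hence $\|W\|_{L^2}^2\les\Lambda$. The equation $(\p_t+u\cdot\nabla)\eta=-W\cdot\nabla\xi_v$ gives $\|\eta\|_{L^2}\les\Lambda^{1/2}D^{-2}$, and clearly $\|\eta\|_{L^\infty}\les D^{-1}$. By interpolation and~\eqref{eq:ur},
\begin{equation}\label{eq:br}
\|\eta\|_{L^3}+\|b_r/r\|_{L^\infty}\les\Lambda^{1/3}D^{-5/3}.
\end{equation}
Next, we have
\[
(\p_t+u\cdot\nabla)(r\eta)=\frac{v_r}{r}\,r\eta+W_r\eta-rW\cdot\nabla\xi_v .
\]
In $L^{6/5}$, the second term is at most $\|W\|_{L^2}\|\eta\|_{L^3}\les D^{-1}$. The third is $\les D^{-1}|\mathcal S|^{1/3}\|W\|_{L^2(\mathcal S)}\les\|W\|_{L^2(\mathcal S)}$. Since $\|b\|_{L^2}\le C\|r\eta\|_{L^{6/5}}$, Gr\"onwall's inequality yields
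\begin{equation}\label{eq:b}
\|b(t)\|_{L^2}\les D^{-1}+\int_0^t\|W\|_{L^2(\mathcal S)}\,dt' .
\end{equation}
In particular, $\|b\|_{L^2}^2+\|w\|_{L^2}^2\les\Lambda$. The interior estimate for the div-curl system on unit balls now gives
\begin{equation}\label{eq:bpoint}
|b(x)|\les\Lambda^{1/2}+\la x\ra/D .
\end{equation}

2. \emph{Moments of the ring.} Let $I=\int r^2\,dm$ and $J=\int\la x\ra r^2\,dm$. By~\eqref{eq:moments},
\[
I'=2\int\frac{v_r+b_r}{r}\,r^2\,dm,
\]
so $I\les1$ by~\eqref{eq:v} and~\eqref{eq:br}. Similarly, \eqref{eq:moments} and~\eqref{eq:bpoint} give $J'\les\Lambda+J$, so $J\les\Lambda$. Returning to the equation for $I$, we find $I'=2sI+O(\Lambda/D)$. Since $I(0)\le(1+a)^2$, we conclude that
\begin{equation}\label{eq:impulse}
\iint\sqrt{rr'}\,dm\,dm\le\int r\,dm\le I^{1/2}\le\lambda+o(1/\Lambda)\qquad\text{at }t=T.
\end{equation}

3. \emph{Localization of the energy.} Let $m'$ be the restriction of $m$ to $\{|y|\ge D^{1/2}\}$. The bound on $J$ gives $\int r^2\,dm'\les\Lambda D^{-1/2}$, and thus $\int r\,dm'\les\Lambda^{1/2}D^{-1/4}$. By~\eqref{eq:part}, the velocity generated by $m'$ has squared $L^2$ norm $\les\Lambda^{3/2}D^{-1/4}$. The velocity generated by $m-m'$ is $O(|x|^{-2})$ for $|x|\ge2D^{1/2}$, because $\int r\,dm\les1$. Therefore
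\begin{equation}\label{eq:far}
\int_{|x|\ge2D^{1/2}}|w|^2\,dx\les\Lambda^{3/2}D^{-1/4}.
\end{equation}
We insert $\|W\|_{L^2(\mathcal S)}\le\|w\|_{L^2(\mathcal S)}+\|b\|_{L^2}$ into~\eqref{eq:b} and apply Gr\"onwall's inequality again. This gives $\|b\|_{L^2}\les\Lambda D^{-1/8}$.

4. \emph{Growth of the energy.} By the last bound, \eqref{eq:v}, and~\eqref{eq:far}, the right-hand side of~\eqref{eq:W} equals
\[
-2s\int w\cdot Aw\,dx+O(\Lambda^2D^{-1/8}).
\]
Since $s\ge0$ and $\xi_1\ge0$, inequality~\eqref{eq:work} implies $\frac d{dt}\|W\|_{L^2}^2\ge s\|W\|_{L^2}^2-o(1)$. With~\eqref{eq:E0}, we obtain
\[
\|w(T)\|_{L^2}^2\ge\lambda(\Lambda-C)-o(1).
\]

5. \emph{Concentration.} From now on $t=T$. By~\eqref{eq:F} and~\eqref{eq:impulse}, there is an absolute constant $C_1>0$ such that, for small $a$,
\[
\iint\sqrt{rr'}\log_+\frac1\sigma\,dm\,dm\ge\lambda(\Lambda-C_1).
\]
Let $\log K=C_1+2$. We have $\log_+\frac1\sigma\le\Lambda-\log K+\log_+\frac{Ka}\sigma$. Using~\eqref{eq:impulse} once more, the terms of size $\Lambda$ cancel, and
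\[
\iint\sqrt{rr'}\log_+\frac{Ka}\sigma\,dm\,dm\ge2\lambda-o(1)\ge\lambda .
\]
Put $m_*(y)=m\{y':\sigma\le Ka\}\le1$. We apply~\eqref{eq:log} with $\tau=Ka$ and $\ell=a\lambda^{-1}\la r\ra^{-3/2}$ to get
\[
\lambda\le C\int r\log(\lambda\la r\ra)\,m_*(y)\,dm(y)+C\lambda^{-1}.
\]
The region $r\le\lambda L^{-2}$ contributes at most $C\lambda/L$ to the integral. So does the region $r\ge\lambda L^2$, because $I\le2\lambda^2$. The remaining region contributes at most $C\lambda L$ times the supremum of $m_*$ over it. If $\lambda_0$ is large, then $m_*(y_*)\ge c/L$ at some point $y_*$ of that region. This proves~\eqref{eq:concentration}.
\end{proof}

\begin{proposition}\label{prop:heavy}
Suppose that $\theta(Z)>\kappa$. For every $M$ there are an axisymmetric Euler solution $u$ and $T>0$ with $\|u(T)\|_{\cB_\infty}>M\|u(0)\|_{\cB_1}$.
\end{proposition}

\begin{proof}
By hypothesis and~\eqref{eq:doubling}, there is $\delta>0$ such that $N^{-3\delta}\Phi(N)$ is unbounded over dyadic $N\ge1$. Hence there are arbitrarily small dyadic $a$ with
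\begin{equation}\label{eq:record}
\Phi(N)\le(Na)^{3\delta}\,\Phi(1/a)\qquad\text{for all dyadic }1\le N\le1/a .
\end{equation}
In particular, $\Phi(1/a)\ge ca^{-3\delta}$. Fix a large $\lambda$, and apply Proposition~\ref{prop:stretch} with such an $a$ and a dyadic $D$. The constants below do not depend on $\lambda$, provided that $a$ is small in terms of $\lambda$.

By~\eqref{eq:ringnorm}, \eqref{eq:record}, and~\eqref{eq:doubling}, we have $\|w^a\|_{\cB_1}\le C\Phi(1/a)$. By scaling,
\[
\|v(0)\|_{\cB_1}=D^{1+3/p}\|\bar v(0)\|_{\cB_1}=o(a^{-3\delta}).
\]
Therefore
\begin{equation}\label{eq:initial}
\|u(0)\|_{\cB_1}\le C\Phi(1/a).
\end{equation}

We turn to time $T$. Let $h=2Kar_*$, and let $x_*$ be a point of the circle $\cC$ determined by $y_*$. The part $r\xi_2$ of the vorticity is bounded by $C_\lambda r/D$, so it contributes $o(1)$ to the two averages which follow.

Each circle of the non-negative part $r\xi_1$ makes a non-negative contribution to $e_\vartheta\cdot e^{h^2\Delta}\vec\omega(x_*)$, because the Gaussian decreases with the angle. Each circle with $|y-y_*|\le h$ contributes at least $ch^{-2}$ per unit circulation. By~\eqref{eq:concentration},
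\[
|e^{h^2\Delta}\vec\omega(x_*)|\ge ch^{-2}L^{-1}.
\]
On the other hand, $r\xi_1$ has total circulation one, so
\[
\big(N^3\la N\cdot\ra^{-5}*|\vec\omega|\big)(x_*)\le CN^2,\qquad N\ge1 .
\]
It follows that the frequencies $N\le1/(hL)$ together contribute at most $Ch^{-2}L^{-2}$ to $e^{h^2\Delta}\vec\omega(x_*)$. The frequencies $N\ge L/h$ contribute at most $C\sum N^2(Nh)^{-4}\le Ch^{-2}L^{-2}$. At most $CL$ dyadic frequencies remain. If $\lambda$ is large, one of them satisfies
\[
L^{-1}\le Nh\le L,\qquad|P_Ne^{h^2\Delta}\vec\omega(x_*)|\ge ch^{-2}L^{-2}.
\]

By symmetry, this lower bound holds at every point of $\cC$. The field $P_Ne^{h^2\Delta}\vec\omega$ is the convolution of $P_Nu$ with a kernel bounded by $CN^4\chi(N\cdot)$, uniformly in $h$. Hence
\[
\chi*\big(|P_Nu|(\cdot/N)\big)\ge cN^{-1}h^{-2}L^{-2}
\]
on a translate of $T_{Nr_*}$. Taking norms,
\[
[u(T)]_N\ge c(Nh)^{-2}L^{-2}N^{-\kappa}\Psi(Nr_*)\ge cL^{-4}r_*^\kappa\,\Phi(Nr_*).
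\]
Finally, $Nr_*=Nh/(2Ka)$ is within a factor $CL$ of $1/a$, and $r_*\ge\lambda L^{-2}$. By~\eqref{eq:doubling} and~\eqref{eq:initial},
\[
[u(T)]_N\ge c\lambda^\kappa L^{-C}\,\Phi(1/a)\ge c\lambda^\kappa(\log\lambda)^{-C}\|u(0)\|_{\cB_1}.
\]
Since $\kappa>0$, the factor on the right exceeds $M$ when $\lambda$ is large.
\end{proof}

\subsection{Light rings}

\begin{proposition}\label{prop:light}
Suppose that $Z$ is $2$-convex and $\theta(Z)\le\kappa$. Let $V$ be an anti-parallel flow. Then there are axisymmetric Euler solutions $U_n$ and times $t_n$ such that
\[
\|U_n(0)\|_{\cB_1}\to0,\qquad U_n(t_n)=-V .
\]
\end{proposition}

\begin{proof}
Let $u$ be the Euler solution with initial data $V$, and take $t_n$ from Lemma~\ref{lem:escape}. We set $U_n(t)=-u(t_n-t)$. It suffices to prove that $\|u(t_n)\|_{\cB_1}\to0$.

Put $\mu=1-2\kappa\in(0,1)$. By hypothesis, $\Psi(\rho)^2/\rho\le C\rho^{-3\mu/4}$ for $\rho\ge1$. Thus~\eqref{eq:convex} becomes
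\begin{equation}\label{eq:light}
[u]_N^2\le CN^\mu\int|P_Nu|^2\la Nr\ra^{-3\mu/4}\,dx .
\end{equation}
For fixed $N$, the right-hand side is at most $C_N\int|u|^2\la r\ra^{-3\mu/4}\,dx$. This tends to zero along $t_n$, by Lemma~\ref{lem:escape} and conservation of energy.

It remains to find a summable bound which is uniform in time. For $N\le1$, \eqref{eq:light} gives $[u]_N^2\le CN^\mu$. For $N\ge1$, we write $P_Nu$ in terms of $\omega=r\xi$ and obtain
\[
\|\la r\ra^{-1}P_Nu\|_{L^2}\le CN^{-1}\|\xi\|_{L^2},
\]
where $\|\xi\|_{L^2}$ is conserved. By H\"older's inequality, $\int|P_Nu|^2\la r\ra^{-3\mu/4}\,dx\le CN^{-3\mu/4}$. Splitting~\eqref{eq:light} at $r=1$, we find
\[
[u]_N^2\le CN^{\mu-2}+CN^{\mu/4}N^{-3\mu/4}\le CN^{-\mu/2}.
\]
Dominated convergence completes the proof.
\end{proof}

\subsection{The Navier--Stokes equations}

Let $U$ be an axisymmetric Euler solution on $[0,T]$, and let $\gamma>0$. For dyadic $R$, define
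\begin{equation}\label{eq:rescale}
\phi_R=\gamma R^{3/p}U(R\,\cdot,0),\qquad\nu=\gamma^{-1}R^{-\kappa},\qquad t_R=\nu T/R^2 .
\end{equation}
Then $\|\phi_R\|_{\cB_1}=\gamma\|U(0)\|_{\cB_1}$. Both inequalities in~\eqref{eq:kappa} now enter. As $R\to\infty$, we have $\nu\to0$ and $t_R\to0$ because $p<3$, and $\|\phi_R\|_{L^2}\to0$ because $p>2$.

\begin{proposition}\label{prop:transfer}
Let $g\in H^\infty$ be divergence free, and let $c_0<\|U(T)\|_{\cB_\infty}$. For all large $R$, there is a neighborhood of $g+\phi_R$ in $L^2_\sigma$ such that every Leray--Hopf solution with initial data in this neighborhood satisfies $\|u(t_R)\|_{\cB_\infty}>\gamma c_0$.
\end{proposition}

\begin{proof}
The field
\[
u^\sharp(x,t)=\frac\nu R\,u\Big(\frac xR,\frac{\nu t}{R^2}\Big)
\]
is a Leray--Hopf solution with viscosity $\nu$, and $[u(t_R)]_{NR}=\gamma[u^\sharp(T)]_N$. We compare it with $U+g^\sharp$, where $g^\sharp=\nu R^{-1}g(\cdot/R)$. Up to a gradient, the residual of the latter is
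\[
\mathcal R=-\nu\Delta(U+g^\sharp)+g^\sharp\cdot\nabla U+U\cdot\nabla g^\sharp+g^\sharp\cdot\nabla g^\sharp .
\]
Here $\|g^\sharp\|_{W^{1,\infty}}\le C\nu/R$ and $\|\nabla g^\sharp\|_{H^1}\le C\nu R^{-1/2}$. Therefore $\sup_t\|\mathcal R\|_{L^2}\to0$, while $\nabla(U+g^\sharp)$ remains bounded. The standard relative energy inequality gives
\[
\|u^\sharp(T)-U(T)-g^\sharp\|_{L^2}\le C\|u^\sharp(0)-U(0)-g^\sharp\|_{L^2}+C\sup_t\|\mathcal R\|_{L^2},
\]
with $C$ independent of $R$.

Choose $N$ with $[U(T)]_N>c_0$. By Bernstein's inequality, $P_Nu^\sharp(T)$ is as close as we wish to $P_NU(T)$ in $L^\infty$, once $R$ is large and the neighborhood is small. The Fatou property then gives $[u^\sharp(T)]_N>c_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inflation}]
If $\theta(Z)>\kappa$, we use Proposition~\ref{prop:heavy}. Otherwise $Z$ is $2$-convex, and we use Proposition~\ref{prop:light} with any $V\ne0$. In either case, there is an axisymmetric Euler solution with
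\[
\|U(T)\|_{\cB_\infty}>2M^2\|U(0)\|_{\cB_1}.
\]
Take $\gamma^{-1}=2M\|U(0)\|_{\cB_1}$ and $u_0=\phi_R$ with $R$ large, and apply Proposition~\ref{prop:transfer} with $g=0$. The solution is global and smooth because $\phi_R$ is an axisymmetric flow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
The energy inequality shows that (2) implies (1). Assume (1). By Theorem~\ref{thm:inflation} and~\eqref{eq:sandwich}, we have $p\le2$.

Let $\|f\|_Y=\|f^{1/2}\|_Z^2$ and $k_\rho=\one_{B_\rho}/|B_\rho|$, so that $\|k_\rho\|_Y=c\rho^{6/p-3}$. For $0\le f\in L^1$, the Fatou property and Minkowski's inequality give
\[
\|f\|_Y\le\liminf_{\rho\to0}\|f*k_\rho\|_Y\le c\|f\|_{L^1}\liminf_{\rho\to0}\rho^{6/p-3}.
\]
Since $Z$ is non-trivial, $p=2$ and $\|f\|_Y\le c\|f\|_{L^1}$. Conversely, if $f$ is supported in $B_\rho$, then $f*k_{2\rho}\ge\frac18\|f\|_{L^1}k_\rho$. Hence $\|f\|_Y\ge\frac c8\|f\|_{L^1}$, and the general case follows by monotonicity.
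\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Consider the data for which every Leray--Hopf solution satisfies $\|u(t)\|_{\cB_\infty}>M$ at some time $0<t<1/M$. Let $\mathcal O_M$ be the interior of this set in $X$.

Let $g\in X\cap H^\infty$ and $M'\ge M$. Choose $U$ and $\gamma$ as in the proof of Theorem~\ref{thm:inflation}, with $M'$ in place of $M$. For large $R$, we have $\|\phi_R\|_X\le C/M'$, and Proposition~\ref{prop:transfer} shows that $g+\phi_R\in\mathcal O_M$. Thus $\mathcal O_M$ is open and dense, and $\bigcap_{M\in\mathbb N}\mathcal O_M$ is the required residual set.
\end{proof}

\section{Examples}\label{sec:examples}

In this section, we apply the results to the sparseness classes and to the classical function spaces.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We first show that a small Morrey norm forces sparseness. Let $f\in H^\infty$ and $H=\|\nabla^kf\|_\infty$, and suppose that $\nabla^kf$ is not sparse at scale $\ell$. Then, for some ball $B_\ell$, some component, and some sign,
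\[
\pm\int_{B_\ell}\p^\zeta f_i\,dx\ge\big(\varepsilon(1+\beta)-1\big)H|B_\ell| .
\]
Let $\psi$ be a cutoff function which equals one on $B_\ell$ and vanishes outside the concentric ball of radius $(1+c)\ell$, where $c=c(\varepsilon,\beta)$ is small. Integration by parts gives
\[
cH\ell^3\le\Big|\int f_i\,\p^\zeta\psi\,dx\Big|\le C\ell^{3-k-3/p}\|f\|_{\cM^p_2}.
\]
Consequently,
\begin{equation}\label{eq:mixing}
\nabla^kf\text{ is sparse at every scale }\ell>C\|f\|_{\cM^p_2}^\alpha\|\nabla^kf\|_\infty^{-\alpha}.
\end{equation}

The norm $Z=\cM^p_2$ is $2$-convex. A ball of radius $\rho'\ge1$ meets $T_\rho$ in a set of measure at most $C\min(\rho',\rho)$, so $\Psi(\rho)\le C\rho^\kappa$. Proposition~\ref{prop:light} therefore applies. Fix an anti-parallel flow $V\ne0$. We choose $\gamma$, $n$, and $R$ large, in this order, and take $u_0=\phi_R$ from~\eqref{eq:rescale} with $U=U_n$ and $T=t_n$.

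By~\eqref{eq:sandwich}, $\|u_0\|_{\cM^p_2}\le\gamma\|U_n(0)\|_{\cB_1}$, which is as small as we wish once $n$ is large. With~\eqref{eq:mixing}, this proves (1) and the first half of (3).

If a solution of the Euler equations belongs to $C([0,T];H^\infty)$, then the Navier--Stokes solutions with the same data converge to it in $C([0,T];H^m)$ for every $m$ as $\nu\to0$, see~\cite{Con}. Hence
\[
u(x,t_R)=\gamma R^{3/p}V_R(Rx),\qquad V_R\to-V\quad\text{in every }H^m\text{ as }R\to\infty .
\]
The second half of (3) follows when $\gamma$ is large in terms of $V$ and $M$.

Finally, consider a point at which a component of $\nabla^kV_R$ attains the value $\pm\|\nabla^kV_R\|_\infty$. This component keeps its sign and exceeds $\beta\|\nabla^kV_R\|_\infty$ in modulus on a ball about that point, whose radius $\ell_0$ depends only on $V$, $k$, and $\beta$. Thus $\nabla^ku(t_R)$ is sparse at no scale $\ell\le\ell_0/R$. Since $\|\nabla^ku(t_R)\|_\infty^{-\alpha}\le C\gamma^{-\alpha}R^{-1}$, we obtain (2) for large $\gamma$.
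\end{proof}

The proof of~\eqref{eq:mixing} also works for $p=2$, where $\cM^2_2=L^2$, and it then recovers the \emph{a priori} sparseness of~\cite{GX}. The exponent $1/(k+\frac32)$ is therefore the exact threshold for propagation in the supercritical range.

We now list some of the norms which inflate, always with $2<p<3$.

1. \emph{Lebesgue and Lorentz spaces.} For $Z=L^{p,q}$, $1\le q\le\infty$, we have $\theta(Z)=1/p>\kappa$. Thin rings are heavy, and~\eqref{eq:sandwich} gives inflation in $L^{p,q}$. In the same way, the choice $Z=L^{r,q}$ with $3/r=1+3/p$ gives inflation of the vorticity in $L^{r,q}$ for $6/5<r<3/2$. Thus no Lebesgue bound on the vorticity in the gap is propagated beyond the exponent $6/5$ which appears in~\cite{BFG}.

2. \emph{Sobolev, Besov, and Triebel--Lizorkin spaces.} The norm $Z=L^r$ is $2$-convex for $r\ge2$, and $\theta(Z)=1/r>\kappa$ for $1\le r\le2$. We obtain inflation from $\dot B^s_{r,1}$ to $\dot B^s_{r,\infty}$, and in every space between them, whenever
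\[
-\frac32<s-\frac3r<-1 .
\]
The value $s=0$ is included.

3. \emph{Morrey spaces.} For $2\le q\le p$, the norm $\cM^p_q$ is $2$-convex, and Theorem~\ref{thm:inflation} applies. For $1\le q<2$, we use the embeddings $\cM^p_2\subset\cM^p_q\subset\dot B^{-3/p}_{\infty,\infty}$ and Theorem~\ref{thm:sparse}(3). In particular, no bound
\[
\int_{B_\rho(x)}|u|^2\le C\rho^\mu\quad\text{for all balls},\qquad0<\mu<1,
\]
on the concentration of the energy is propagated.

4. \emph{Anisotropic spaces.} We did not assume invariance under rotations. The mixed norms $L^{p_1}_{x_1}L^{p_2}_{x_2}L^{p_3}_{x_3}$ with $p_i\ge2$ are $2$-convex, so they inflate whenever $1<\sum1/p_i<3/2$.

Our method does not reach every translation invariant norm. When thin rings are light, we need $2$-convexity to pass from one ring to a superposition of many, and we do not know whether this assumption can be removed.

\begin{thebibliography}{99}

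\bibitem{AHK} H. Abidi, T. Hmidi, and S. Keraani. On the global well-posedness for the axisymmetric Euler equations. \emph{Math. Ann.}, 347, 2010.

\bibitem{AB} D. Albritton and Z. Bradshaw. Remarks on sparseness and regularity of Navier--Stokes solutions. \emph{Nonlinearity}, 35, 2022. arXiv:2110.02187.

\bibitem{BCM} D. Benedetto, E. Caglioti, and C. Marchioro. On the motion of a vortex ring with a sharply concentrated vorticity. \emph{Math. Methods Appl. Sci.}, 23, 2000.

\bibitem{BL} J. Bourgain and D. Li. Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces. \emph{Invent. Math.}, 201, 2015.

\bibitem{BP} J. Bourgain and N. Pavlovi\'c. Ill-posedness of the Navier--Stokes equations in a critical space in 3D. \emph{J. Funct. Anal.}, 255, 2008.

\bibitem{BFG} Z. Bradshaw, A. Farhat, and Z. Gruji\'c. An algebraic reduction of the `scaling gap' in the Navier--Stokes regularity problem. \emph{Arch. Ration. Mech. Anal.}, 231, 2019.

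\bibitem{Cal} C. P. Calder\'on. Existence of weak solutions for the Navier--Stokes equations with initial data in $L^p$. \emph{Trans. Amer. Math. Soc.}, 318, 1990.

\bibitem{CJ} K. Choi and I.-J. Jeong. On vortex stretching for anti-parallel axisymmetric flows. \emph{Amer. J. Math.}, 147, 2025.

\bibitem{Con} P. Constantin. Note on loss of regularity for solutions of the 3-D incompressible Euler and related equations. \emph{Comm. Math. Phys.}, 104, 1986.

\bibitem{EY} K. Egamberganov and Y. Yao. Growth estimates for axisymmetric Euler equations without swirl. Preprint, 2025.

\bibitem{Elg} T. M. Elgindi. Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$. \emph{Ann. of Math.}, 194, 2021.

\bibitem{FGL} A. Farhat, Z. Gruji\'c, and K. Leitmeyer. The space $B^{-1}_{\infty,\infty}$, volumetric sparseness, and 3D NSE. \emph{J. Math. Fluid Mech.}, 19, 2017.

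\bibitem{FS} H. Feng and V. \v{S}ver\'ak. On the Cauchy problem for axi-symmetric vortex rings. \emph{Arch. Ration. Mech. Anal.}, 215, 2015.

\bibitem{Gru} Z. Gruji\'c. A geometric measure-type regularity criterion for solutions to the 3D Navier--Stokes equations. \emph{Nonlinearity}, 26, 2013.

\bibitem{GX} Z. Gruji\'c and L. Xu. Asymptotic criticality of the Navier--Stokes regularity problem. \emph{J. Math. Fluid Mech.}, 26, 2024.

\bibitem{GMT} S. Gustafson, E. Miller, and T.-P. Tsai. Growth rates for anti-parallel vortex tube Euler flows in three and higher dimensions. Preprint, 2023.

\bibitem{KS} A. Kiselev and V. \v{S}ver\'ak. Small scale creation for solutions of the incompressible two-dimensional Euler equation. \emph{Ann. of Math.}, 180, 2014.

\bibitem{Lad} O. A. Ladyzhenskaya. Unique global solvability of the three-dimensional Cauchy problem for the Navier--Stokes equations in the presence of axial symmetry. \emph{Zap. Nauchn. Sem. LOMI}, 7, 1968.

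\bibitem{LR} Z. Lei and X. Ren. A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing. arXiv:2611.41379, 2026.

\bibitem{Luo1} X. Luo. Illposedness of incompressible fluids in supercritical Sobolev spaces. Preprint, 2024.

\bibitem{Luo2} X. Luo. Sharp norm inflation for 3D Navier--Stokes equations in Besov spaces. Preprint, 2025.

\bibitem{MB} A. J. Majda and A. L. Bertozzi. \emph{Vorticity and incompressible flow}. Cambridge University Press, 2002.

\bibitem{NGS} P. K. Newton, J. D. Gibbon, and K. R. Sreenivasan. Recent AI constructions of Navier--Stokes singularities viewed in the light of classical vortex dynamics. arXiv:2612.09131, 2026.

\bibitem{OAI} OpenAI. Finite time blowup for Navier--Stokes. Manuscript, September 2026.

\bibitem{Tao} T. Tao. Why global regularity for Navier--Stokes is hard. In \emph{Structure and randomness}. American Mathematical Society, 2008.

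\bibitem{UY} M. R. Ukhovskii and V. I. Yudovich. Axially symmetric flows of ideal and viscous fluids filling the whole space. \emph{J. Appl. Math. Mech.}, 32, 1968.

\end{thebibliography}

\end{document}
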